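\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\SL}{SL}
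\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}

\title[Minimal rank growth in cubic and quartic fields]{Minimal rank growth of elliptic curves in cubic and quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lemke Oliver and Thorne proposed an analogue of Goldfeld's conjecture in which a fixed elliptic curve $E/\Q$ is twisted by the degree $d$ $S_d$-fields, ordered by discriminant. Let $d=3$ or $4$, and suppose that $E$ has no rational $2$-torsion and nonintegral $j$-invariant. We prove that $E$ gains no points over a positive proportion of these fields, and that its $2^\infty$-Selmer rank grows by exactly one over a positive proportion. The main step is to show that $|\Sel_2(E/K)|/|\Sel_2(E/\Q)|$ has average at most $3$ over a density one set of cubic fields $K$. For this we parametrize Selmer elements by Lagrangian subspaces in a space of $2\times2\times2$ cubes.
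\end{abstract}

\maketitle

\section{Introduction and statement of results}

Fix an elliptic curve $E/\Q$. Goldfeld's conjecture \cite{Goldfeld} predicts that the rank of $E$ is unchanged over half of all quadratic fields and rises by one over the other half. Smith \cite{Smith} has proved this for $2^\infty$-Selmer ranks. A converse theorem that carries his result over to Mordell--Weil and analytic ranks has recently been announced \cite{OpenAI}; see also \cite{BT}.

Lemke Oliver and Thorne \cite{LOT} asked the same question for nonabelian extensions. Write $\cF_d(X)$ for the set of degree $d$ fields $K$ with $|\Disc(K)|\le X$ whose Galois closure has group $S_d$. They constructed $\gg X^{c_d-\epsilon}$ such fields over which the rank grows, where $c_3=1/3$ and $c_4=1/4$. They expect that the growth is in fact $0$ or $1$ for almost every $K$, as dictated by the root number $w(E,\rho_K)=w(E/K)/w(E/\Q)$. For $d=3$ and $4$ we have $\#\cF_d(X)\sim a_dX$ by \cite{DH,Bhargava}, and we show that each of the two predicted behaviors accounts for $\gg X$ fields. Let $\rk_2(E/K)$ denote the corank of the $2^\infty$-Selmer group.

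\begin{theorem}\label{thm:main}
Let $E/\Q$ be an elliptic curve with $E(\Q)[2]=0$ and $j(E)\notin\Z$. Let $d\in\{3,4\}$ and $r\in\{0,1\}$. Then there are $\gg X$ totally real fields $K\in\cF_d(X)$ with
\[
\rk_2(E/K)=\rk_2(E/\Q)+r.
\]
In particular, $E(K)=E(\Q)$ for a positive proportion of $K\in\cF_d(X)$.
\end{theorem}

The hypotheses hold for $100\%$ of elliptic curves ordered by height. The condition on $j(E)$ serves only to change a root number. It may be dropped when $(d,r)=(3,0)$, and when $d=4$ and $w(E/\Q)=(-1)^r$. The Mordell--Weil rank grows by no more than $\rk_2$ does, and over a totally real field the parity of $\rk_2$ is known to match the root number. The case $r=1$ therefore gives the following.

\begin{corollary}
Let $E$ and $d$ be as in Theorem \ref{thm:main}. Under the parity conjecture, $\rk E(K)=\rk E(\Q)+1$ for a positive proportion of $K\in\cF_d(X)$.
\end{corollary}

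For cubic fields our proportions are explicit and do not depend on $E$. By a \emph{family} we mean the set of noncyclic cubic fields $K$ for which $K\otimes\Q_v$ is prescribed at finitely many places $v$, including all $v\mid N_E\infty$. Every family has positive density, and $w(E,\rho_K)$ is constant on it. Fields are always ordered by absolute discriminant. ``At least'' refers to lower density and ``at most'' to upper density.

\begin{theorem}\label{thm:cubic}
Suppose that $E(\Q)[2]=0$, and let $\cF$ be a family.
\begin{enumerate}
\item For each $r\ge2$, the proportion of $K\in\cF$ with $\rk E(K)\ge\rk E(\Q)+r$ is at most $2/(2^r-1)$.
\item If $\cF$ is totally real with root number $+1$, then $E(K)=E(\Q)$ for at least $1/3$ of $K\in\cF$.
\item If $\cF$ is totally real with root number $-1$, then $\rk_2(E/K)=\rk_2(E/\Q)+1$ for at least $5/6$ of $K\in\cF$.
\end{enumerate}
\end{theorem}

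All of these results come from a bound for an average of Selmer groups.

\begin{theorem}\label{thm:selmer}
Suppose that $E(\Q)[2]=0$. Every family has a subset of relative density one on which the average of $|\Sel_2(E/K)|/|\Sel_2(E/\Q)|$ has limit superior at most $3$.
\end{theorem}

The constant $3$ is the value suggested by the model of Poonen and Rains \cite{PR}, so we expect it to be sharp.

Let us compare these theorems with earlier work. Upper bounds for the rank growth in nonabelian cubic and quartic fields have been obtained by fixing a resolvent. Keliher \cite{Keliher} found infinitely many quartic fields with a given cubic resolvent over which suitable curves do not gain rank. Keliher and Park \cite{KP} treated cubic fields with a given quadratic resolvent, and Shnidman and Weiss \cite{SW} treated radical extensions for curves with a $3$-isogeny. In these settings one twists a fixed Galois module by a varying character, as in the work of Mazur and Rubin \cite{MR} and of Smith. A given resolvent accounts for only $O(X^{1/2+\epsilon})$ fields, however, and in Theorem \ref{thm:selmer} the Galois module changes with $K$. Fornea \cite{Fornea} showed that the analytic rank of many curves grows over a positive proportion of quintic fields, but this gives no upper bound for the growth.

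The closest analogue of Theorem \ref{thm:selmer} is the theorem of Bhargava, Shankar, and Swaminathan \cite{BSS} that the second moment of $|\Sel_2|$ over all elliptic curves is at most $15$. In the notation below, their problem concerns modules $M_K\otimes M_L$ in which $L=\Q^3$ and $K$ is given by a monic polynomial. In ours, $L$ is a field and $K$ is a general cubic field. We use a different parametrization and a different way of counting.

\section{Organization of the paper and the strategy of the proof}

Let $L$ be the cubic field generated by a point of order two on $E$. In Section \ref{sec:selmer} we split off the new part of $\Sel_2(E/K)$. It lies in $H^1(\Q,A_K)$, where $A_K$ is a module of order $16$ that depends symmetrically on $K$ and $L$.

The group $\Hb=\Res_{L/\Q}\PGL_2$ acts on the cone $\cC$ over the Lagrangian Grassmannian of an eight-dimensional symplectic space. In Section \ref{sec:param} we show that the generic orbits are indexed by cubic polynomials, and that the stabilizers are the modules $A_K$. A typical cubic field of discriminant $X$ is defined by a polynomial whose leading coefficient $n$ has size $X^{1/4}$. We fix $n$, as in \cite{BHS}. Selmer elements then become Lagrangian sublattices of \emph{bounded} covolume in a collection of about $n^3$ symplectic lattices.

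No one of these lattices has enough points for an asymptotic count. However, the lattices fill out orbits of a maximal connected subgroup of $\Sp_8$, and these equidistribute by a theorem of Einsiedler, Margulis, Mohammadi, and Venkatesh \cite{EMMV}. Siegel's mean value formula then gives the average count. The pairing of these two tools goes back to \cite{EMM}, and as in that paper the difficulty lies in the cusp, which we treat in Section \ref{sec:cusp}. A lattice has a vector of length $\xi$ with probability about $\xi^8$, and it may then contain $\xi^{-8}$ Lagrangians, so a first moment only just fails. We gain a small power by moving the lattice with small split primes, in the spirit of \cite{EV}.

In Section \ref{sec:cubic} we assemble the count and prove the results on cubic fields. As in \cite{BS}, the constant $3$ is one more than a Tamagawa number. We count only classes that are nontrivial at an auxiliary prime, which allows us to keep all the orbits compact, and we recover the other classes by duality. Finally, in Section \ref{sec:quartic} we obtain quartic fields from cubic ones by twisting at a fixed finite set of primes.

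\section{Properties of the Selmer group}\label{sec:selmer}

From now on $E$ is given by $y^2=\phi_E(x)$ with $\phi_E$ a monic irreducible cubic, and $L=\Q[x]/(\phi_E)$. For a cubic \'etale algebra $K$ over a field $k\supseteq\Q$, let $M_K$ be the kernel of the norm $\Res_{K/k}\mu_2\to\mu_2$. Its three nonzero elements are permuted in the same way as the embeddings of $K$. Thus $E[2]\simeq M_L$. Put
\[
A_K=M_K\otimes M_L .
\]
Because $3$ is odd, we have $\Res_{K/k}E[2]=E[2]\oplus A_K$. On cohomology the projection to the first summand is corestriction followed by restriction, which respects Kummer images. For a cubic field $K$ we therefore have
\[
\Sel_2(E/K)=\Sel_2(E/\Q)\oplus\Sel(K),
\]
where $\Sel(K)\subseteq H^1(\Q,A_K)$ is cut out by local conditions $\cL_v\subseteq H^1(\Q_v,A_K)$ depending only on $E$ and $K\otimes\Q_v$.

\begin{lemma}\label{lem:basic}
Let $K\not\simeq L$ be a cubic field.
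\begin{enumerate}
\item Each $\cL_v$ is its own annihilator under the local Tate pairing. It is the unramified subgroup if $v\nmid2N_E\infty$.
\item The ratio $|\cL_v|/|A_K(\Q_v)|$ is $4$ if $v=2$, is $1/4$ if $v=\infty$, and is $1$ otherwise.
\item We have $\rk E(K)-\rk E(\Q)\le\rk_2(E/K)-\rk_2(E/\Q)\le\dim\Sel(K)$, and the last two quantities have the same parity.
\item If $K$ is totally real, then $(-1)^{\dim\Sel(K)}=w(E,\rho_K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from the standard facts about local Kummer images over $K$ and over $\Q$. For (3), the Mordell--Weil group tensored with $\Q_2/\Z_2$ and the $2^\infty$-Selmer group split in the same way as above. The $2$-torsion of the latter is $\Sel_2$ since $E(K)[2]=0$, and the parity statement comes from the Cassels--Tate pairing. Part (4) is then the $2$-parity conjecture over totally real fields. This is a theorem, completed by Green and Maistret \cite{GM} after work of Monsky, Nekov\'a\v{r}, and the Dokchitsers.
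\end{proof}

We will also use the fact \cite[Section 3]{LOT} that for fixed $d$, only finitely many degree $d$ $S_d$-fields $K$ satisfy both $\rk E(K)=\rk E(\Q)$ and $E(K)\ne E(\Q)$.

\section{A parametrization by Lagrangian subspaces}\label{sec:param}

\subsection{The construction}
Let $V$ be the span of $1$ and $x$, with the alternating form given by $\langle1,x\rangle=1$. We regard $Y=V^{\otimes3}$ as the space of polynomials of degree at most one in each of $x_1,x_2,x_3$. It carries the product symplectic form $\omega$. Give $Y$ the $\Q$-structure in which the Galois group permutes the $x_i$ as it permutes the embeddings of $L$. This is a space of twisted Bhargava cubes \cite{GS}. There are natural maps
\[
H:=\Res_{L/\Q}\SL_2\to\Sp(Y),\qquad \Hb:=\Res_{L/\Q}\PGL_2\hookrightarrow\mathrm{PGSp}(Y).
\]
The $H$-invariants on $Y$ are generated by Cayley's quartic form $\Delta$, for which $\Delta(a+bx_1x_2x_3)=a^2b^2$.

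Let $\cC\subset\wedge^4Y$ consist of the nonzero vectors $y_1\wedge\dots\wedge y_4$ for which the $y_i$ span a Lagrangian subspace. A similitude $g$ with multiplier $\nu$ acts on $\cC$ by $\nu^{-2}\wedge^4g$, and this defines an action of $\mathrm{PGSp}(Y)$. We have $\cC\simeq\Sp_8/(\SL_4\ltimes\mathbb{G}_a^{10})$. Thus $\cC$ has dimension $11$, and it carries an invariant volume form $dz$, which is homogeneous of degree $5$.

Given $\phi=x^3+t_1x^2+t_2x+t_3$, set
\begin{align*}
y_1&=x_1-x_2, & y_3&=x_1x_2+x_1x_3+x_2x_3+2t_1x_1+t_2,\\
y_2&=x_2-x_3, & y_4&=x_1x_2x_3-t_2x_1-2t_3 .
\end{align*}
These vectors span a Lagrangian, and a permutation of the variables multiplies their wedge product by its sign. Hence
\[
z_\phi:=\sqrt{\Disc(L)}\;y_1\wedge y_2\wedge y_3\wedge y_4
\]
is a point of $\cC$ defined over the same field as $\phi$. Substituting directly, one finds that
\begin{equation}\label{eq:equiv}
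x\mapsto x+t\ \text{ takes $z_\phi$ to }z_{\phi(x+t)},\qquad x\mapsto x/a\ \text{ takes $z_\phi$ to }a^{-1}z_{a^3\phi(x/a)}.
\end{equation}

Let $\cA$ be the variety of separable $\phi$ with $t_1=0$, and write $d\phi=dt_2\,dt_3$. For separable $\phi$, write $A_\phi$ for $A_K$ with $K=k[x]/(\phi)$. For each root $\theta$ of $\phi$, define $\sigma_\theta\in\mathrm{GL}(V)$ by
\[
\sigma_\theta(1)=x-\theta,\qquad\sigma_\theta(x-\theta)=\phi'(\theta).
\]
The three maps $\sigma_\theta$ anticommute, and $\sigma_\theta^2=\phi'(\theta)$. They generate a copy of $M_K$ in $\PGL_2$. It is classical that this is the stabilizer of $\phi$, viewed as a binary quartic form in $\mathrm{Sym}^4V\otimes\det^{-2}$; see \cite{BS}.

\begin{lemma}\label{lem:stab}
Let $\phi,\tilde\phi\in\cA$. If $z_\phi$ and $z_{\tilde\phi}$ lie in one geometric $\Hb$-orbit, then $\phi=\tilde\phi$. The stabilizer of $z_\phi$ is $A_\phi$. If $dh$ is an invariant volume form on $\Hb$, then the map $(h,\phi)\mapsto hz_\phi$ pulls $dz$ back to $J\,dh\,d\phi$ for a constant $J\in\Q^\times$.
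\end{lemma}

\begin{proof}
View four elements of $Y$ as vectors in the span of $x_2,x_3,x_2x_3,1$ with coefficients linear in $x_1$. Their determinant is a quartic in $x_1$, and this defines an equivariant map $\cC\to\mathrm{Sym}^4V\otimes\det^{-2}$. For $y_1,\dots,y_4$ the determinant is $-2\phi(x_1)$. The same holds, up to sign, for $x_2$ and $x_3$. The two invariants of this quartic determine $t_2$ and $t_3$, which proves the first claim. It also follows that the stabilizer of $z_\phi$ lies in $M_K^3$.

Let $\tau=\phi'(\theta)^{-1}\sigma_\theta\otimes\sigma_\theta\otimes1\in\Sp(Y)$. To find its effect we may translate so that $\theta=0$, whence $t_3=0$ and $\phi'(\theta)=t_2$. Then
\[
\tau y_1=-y_1,\qquad\tau y_2=-t_2^{-1}y_4,\qquad\tau y_3=y_3-2t_1y_1,\qquad\tau y_4=-t_2y_2,
\]
so $\tau$ fixes $z_\phi$. By symmetry, the stabilizer contains every triple in $M_K^3$ with trivial product, and these triples form the module $A_\phi$. It contains nothing else, because $\sigma_\theta\otimes1\otimes1$ takes $y_1$ to $t_2-x_1x_2$, which is not in the span of the $y_i$.

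The pullback of $dz$ to $\Hb\times\mathbb{G}_a^2$ is $J(t_2,t_3)\,dh\,d\phi$ for some polynomial $J$. By \eqref{eq:equiv} it has weight $5-2-3=0$, so it is constant. It is nonzero because the map has finite fibers over $\cA$ and both sides have dimension $11$.
\end{proof}

\subsection{Rational orbits}
A class $c\in H^1(k,A_\phi)$ has an image in $H^1(k,\Hb)$, which is a quaternion algebra $B_c$ over $L\otimes k$. Twisting by such an algebra $B$ produces groups $H_B$ and $\Hb_B$ and a variety $\cC_B$, and these inherit the forms $dh$ and $dz$. By Lemma \ref{lem:stab}, an open subset of $\cC_B$ maps to $\cA$ with homogeneous fibers. By Galois descent (see \cite{BGW}), the $\Hb_B(k)$-orbits of rational points above $\phi$ correspond to the classes $c$ with $B_c=B$, and each has stabilizer $A_\phi(k)$.

Define $Q(c)=\cores B_c\in\mathrm{Br}(k)[2]$. This is the class of the twist of $\mathrm{End}(Y)$ by $c$. If $\cores B=0$, then the twist of $Y$ exists as a $k$-vector space $Y_B$, with a symplectic form that is defined up to scalars. A choice of this form identifies $\cC_B$ with the Lagrangian cone of $Y_B$ and normalizes $\Delta$.

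\begin{lemma}\label{lem:Q}
The map $Q$ is a quadratic form on $H^1(k,A_K)$ which does not depend on the choice of $\phi$ defining $K$. Its bilinear form is the cup product, and for $k=\Q_v$ it vanishes on $\cL_v$.
\end{lemma}

\begin{proof}
Let $\tau_{\theta,i}$ be the analogue of $\tau$ with the identity in position $i$. These nine involutions are permuted by the Galois group. Two of them commute if they share an index and anticommute otherwise, and
\[
\prod_i\tau_{\theta,i}=1,\qquad\prod_\theta\tau_{\theta,i}=-1 .
\]
These relations, those of the Mermin--Peres square, present a central extension of $A_K$ by $\pm1$ that depends only on $K$ and $L$. The map $Q$ is its connecting map, so the first assertions follow from \cite[Section 2]{PR}.

Negating all nine generators interchanges the two displayed relations. We thus obtain the same extension if we carry out the construction with $\phi_E$ in place of $\phi$ and $K$ in place of $L$. It follows that $Q(c)$ is also the corestriction of the image of $c$ under
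\begin{equation}\label{eq:qE}
q_E\colon H^1(K,E[2])\to H^1(K,\PGL_2).
\end{equation}
The $2$-covering attached to a class maps to the conic that $q_E$ attaches to it, so $q_E$ vanishes on Kummer classes.
\end{proof}

Unlike $Q(c)$, the algebra $B_c$ does depend on $\phi$.

\begin{lemma}\label{lem:nonsplit}
Suppose that $K$ and $L$ are split over $\Q_p$, and let $0\ne c\in H^1(\Q_p,A_K)$. Then $B_c$ is nonsplit whenever the ratio $t=(\theta_1-\theta_3)/(\theta_1-\theta_2)$ formed from the roots of $\phi$ lies in a certain nonempty open subset of $\Q_p$.
\end{lemma}

\begin{proof}
One of the three components of $c$ in $H^1(\Q_p,M_K)$ is nonzero. It twists the lines spanned by $\sigma_{\theta_1}$ and $\sigma_{\theta_2}$ by square classes $a_1$ and $a_2$, which are not both trivial. Modulo squares we have $\phi'(\theta_1)=t$ and $\phi'(\theta_2)=1-t$, so this component of $B_c$ is $(a_1t,a_2(1-t))$. By symmetry we may assume that $a_2$ is not a square. Now take $t$ small with Hilbert symbol $(a_1t,a_2)=-1$.
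\end{proof}

\subsection{Integral orbits}
Fix a finite set $S_0$ of places containing $\infty$, the primes dividing $6N_E\Disc(L)$, and the primes at which $J$, $dz$, or $dh$ is not a unit. Let $\ell\notin S_0$ and $\ell^2\nmid n$. Call $\phi\in\cA(\Q_\ell)$ \emph{$n$-admissible} if, for some $t\in\Q_\ell$, the polynomial
\[
f(x)=n\phi(x+t)=nx^3+f_1x^2+f_2x+f_3
\]
lies in $\Z_\ell[x]$ and satisfies $\ell^2\nmid n\Disc(f)$. In this case $\ell$ does not divide both $n$ and $f_1$, so at least two roots of $f$ are integral. Consequently $t$ is unique modulo $\Z_\ell$.

\begin{lemma}\label{lem:integral}
There is a set $\mathcal{B}_\ell$ of quaternion algebras over $L\otimes\Q_\ell$ with trivial corestriction, containing only the split algebra if $\ell\nmid n$, with the following properties. Each $B\in\mathcal B_\ell$ comes with a self-dual lattice $\Lambda_B\subset Y_B$, and with a compact open subgroup $\cK_B\subset\Hb_B(\Q_\ell)$ preserving the set $\cC_B^{\mathrm{prim}}$ of points of $\cC_B(\Q_\ell)$ that are primitive in $\wedge^4\Lambda_B$. Moreover:
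\begin{enumerate}
\item If $\phi$ is $n$-admissible and $c\in H^1(\Q_\ell,A_\phi)$ is unramified, then $B_c\in\mathcal{B}_\ell$ and the orbit attached to $c$ contains a primitive point.
\item We have $\vol(\cC_B^{\mathrm{prim}})=1+O(\ell^{-2})$. The sum $\sum_{B\in\mathcal B_\ell}\vol(\cK_B)^{-1}$ is $1+O(\ell^{-2})$ if $\ell\nmid n$, and is $\ell^3(1+O(\ell^{-1}))$ if $\ell\mid n$.
\item The form $n\Delta$ is integral on $\Lambda_B$. The stabilizer of $\Lambda_B$ in $H_B(\Q_\ell)$ has volume at most $1$ if $\ell\nmid n$, and $O(\ell^{-3})$ if $\ell\mid n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\Z_\ell^{\ur}$ and then descend. Let $\Lambda$ be the self-dual lattice with basis
\[
n,\quad x_i,\quad x_ix_j,\quad n^{-1}x_1x_2x_3 .
\]
In each monomial of $\Delta$, the coefficient of $x_1x_2x_3$ occurs at most once more often than the constant coefficient. Hence $n\Delta$ is integral on $\Lambda$. By \eqref{eq:equiv} we may replace $z_\phi$ by $n^{-1}z_g$, where $g=x^3+f_1x^2+nf_2x+n^2f_3$. For this $g$ the vectors $y_1,y_2,y_3,y_4/n$ are part of a basis of $\Lambda$, so $n^{-1}z_g$ is primitive.

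Suppose that $\ell\nmid n$. If $\theta$ is a root of $g$ fixed by inertia, then $g'(\theta)$ is a unit, since $\ell^2\nmid\Disc(g)$. So the inertia invariants of $A_g$ lie in $\Hb(\Z_\ell^\ur)$. By Lang's theorem an unramified class becomes trivial in this group. This gives (1) with $\cK_B=\Hb(\Z_\ell)$, and the assertions about volumes of groups are standard.

Now suppose that $\ell\mid n$. Give $V$ the valuation in which $1$ and $x$ are orthogonal with values $0$ and $1/2$. Then $\Lambda$ consists of the vectors of valuation at least $1/2$ in $V^{\otimes3}$. Let $\cK\subset\Hb(\Q_\ell^\ur)$ be the image of the triples $(h_1,h_2,h_3)$ in which $h_i$ shifts the valuation on $V$ by $k_i/2$, with $k_1+k_2+k_3$ even. It preserves $\Lambda$ up to scalars, and it is an extension of $M_L$ by an Iwahori subgroup.

We claim that $A_g\subset\cK$. As $\ell\nmid\Disc(f)$, the roots of $g$ are unramified. One root $\theta_1$ is a unit, and the others satisfy $\theta_2\equiv\theta_3\equiv0\pmod\ell$ and $v_\ell(\theta_2-\theta_3)=1$. Thus $\sigma_{\theta_2}$ and $\sigma_{\theta_3}$ shift the valuation by $1/2$, and their product is a multiple of $\sigma_{\theta_1}$. A triple with trivial product has even total shift, which proves the claim.

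By Lang's theorem, $H^1(\widehat\Z,\cK)=H^1(\widehat\Z,M_L)$. This group has order $|M_L(\Q_\ell)|$, and it maps injectively to $H^1(\widehat\Z,\Res_{L/\Q}\mu_2)\simeq\mathrm{Br}(L\otimes\Q_\ell)[2]$. Let $\mathcal B_\ell$ be its image. Each cocycle in $\cK$ is a coboundary in $\mathrm{PGSp}(\Lambda)$, again by Lang's theorem, so twisting by it yields a self-dual lattice $\Lambda_B$ and a group $\cK_B$. Part (1) now follows from the claim.

The Iwahori subalgebra has colength three in $\mathfrak{sl}_2(\Z_\ell^\ur)^3$. Counting points on the special fiber therefore gives $\vol(\cK_B)=|M_L(\Q_\ell)|\,\ell^{-3}(1+O(\ell^{-1}))$, as required for (2). The stabilizer of $\Lambda$ in $H(\Q_\ell^\ur)$ is bounded and contains the Iwahori subgroup, so it is parahoric. In no factor does it contain the unipotent element $x\mapsto x+1$ or $1\mapsto1+x/\ell$. It is therefore the Iwahori subgroup, which gives (3).

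In both cases, $\vol(\cC_B^{\mathrm{prim}})=\ell^{-11}(\ell-1)\prod_{i=1}^4(\ell^i+1)$.
\end{proof}

\section{Equidistribution and the geometry of numbers}\label{sec:cusp}

For a group $G$ over $\Q$ we write $[G]=G(\Q)\backslash G(\A)$. Adelic groups and homogeneous spaces carry Tamagawa measure. Fix a finite set $S\supseteq S_0$, and let $n\asymp T$ be a positive squarefree integer prime to $S$, where $T\to\infty$. A \emph{datum of level $n$} consists of:
\begin{itemize}
\item a quaternion \emph{division} algebra $B$ over $L$ with $\cores B=0$;
\item a self-dual lattice $\Lambda\subset Y_B(\Q)$, and a Euclidean norm on $Y_B(\R)$ admitting an orthonormal symplectic basis;
\item a nonnegative function $\Phi=\prod_v\Phi_v\in C_c^\infty(\cC_B(\A))$.
\end{itemize}
For $\ell\notin S$ we require that $\Lambda\otimes\Z_\ell$ be isomorphic to one of the lattices of Lemma \ref{lem:integral}, and that $\Phi_\ell$ be the characteristic function of the primitive points. For $v\in S$ we require that the local data come from a fixed finite list, except that $\Phi_\infty$ may vary in a bounded subset of $C_c^\infty$. Isomorphisms are to respect the groups $H_B$, and may scale the symplectic form by a unit (by $\pm1$ if $v=\infty$). Implied constants may depend on these fixed choices.

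\begin{theorem}\label{thm:mean}
Apart from a set of $o(T)$ integers $n\asymp T$ depending only on $L$ and $T$, we have, uniformly over data of level $n$,
\[
\int_{[H_B]}\sum_{z\in\cC_B(\Q)}\Phi(h^{-1}z)\,dh\le\int_{\cC_B(\A)}\Phi(z)\,dz+o(1).
\]
\end{theorem}

For the rest of this section we drop the subscript $B$. For $h\in H(\A)$, let $\Lambda_h$ be the lattice in $Y(\Q)$ with completions $h_\ell(\Lambda\otimes\Z_\ell)$ and norm $\|h_\infty^{-1}\cdot\|$. Let $\lambda_1\le\dots\le\lambda_4\ll1$ be its first four successive minima. We write $\mu$ for the measure on $[H]$, which has total mass one.

\subsection{Lagrangians in a single lattice}

\begin{lemma}\label{lem:lagr}
In a self-dual symplectic lattice of rank $8$, normed as above, the number of primitive Lagrangian sublattices of covolume at most $R$ is
\[
\ll_{R,\epsilon}\lambda_1^{-\epsilon}\big(\lambda_1^{-15/2}+(\lambda_1\lambda_2\lambda_3\lambda_4)^{-2}\big).
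\]
\end{lemma}

\begin{proof}
By reduction theory we may assume that the lattice has an orthogonal symplectic basis $e_1,\dots,e_4,e_4^*,\dots,e_1^*$ with $\|e_i\|=\lambda_i$ and $\|e_i^*\|=\lambda_i^{-1}$. Let $N\subset\Sp_8$ be the upper unipotent group for this ordered basis. The Bruhat cells are the $N$-orbits of the subspaces $Z_I$, for $I\subseteq\{1,2,3,4\}$, spanned by the $e_i$ with $i\notin I$ and the $e_i^*$ with $i\in I$. The cell $I=\emptyset$ is a point.

In any other cell the number to be estimated is $\ll\sum_Z\mathrm{covol}(Z)^{-s}$ for any fixed $s>0$. A bounded element of $N(\R)$ changes lengths by bounded factors, so we may average this sum over $N(\R)/N(\Z)$. It then unfolds to the integral of $\mathrm{covol}^{-s}$ over $N(\A)Z_I$. Rescaling the coordinates on the cell shows that this integral is $c_I(s)\prod_i\lambda_i^{-b_i}$, where, with $k=|I|$,
\[
b_i=\begin{cases}s-\#\{j\in I:j<i\},&i\notin I,\\ k+1-s+\#\{j\notin I:j>i\},&i\in I.\end{cases}
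\]
Here $c_I(s)$ is the standard intertwining integral with parameter $(s-4,s-3,s-2,s-1)$. By the Gindikin--Karpelevich formula \cite{Langlands}, it converges if the pairing of this parameter with every inverted coroot exceeds $1$. These pairings lie in the first $k$ of the four lists
\[
(s-1,\,2s-3,\,2s-4,\,2s-5),\quad(s-2,\,2s-5,\,2s-6),\quad(s-3,\,2s-7),\quad(s-4).
\]
For $I=\{i\}$ they are the first $5-i$ entries of the first list.

For $I=\{1\}$ we may thus let $s$ decrease to $3$, where $b=(2,2,2,2)$. For the other sets of size $k=1,2,3,4$ we may let $s$ decrease to $5/2$, $7/2$, $4$, $5$ respectively. At these values the sum of the positive $b_i$ is at most $15/2$, $7$, $4$, $0$ respectively.
\end{proof}

\subsection{Short vectors}
Let $0\ne y\in Y(\Q)$. The group $H$ is anisotropic, so it has no nonzero rational unstable vectors \cite{Kempf}, and hence $\Delta(y)\ne0$. Over $\overline\Q$ we may therefore move $y$ to the form $a+bx_1x_2x_3$. Its two decomposable summands are unique and are defined over $k_y=\Q(\sqrt{\Delta(y)})$. They are unstable, so $k_y\ne\Q$.

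The stabilizer $\TT_y$ of $y$ is a form of the torus $\{(a_1,a_2,a_3):a_1a_2a_3=1\}$. Its rational character space is $\rho_L\otimes\chi_{k_y}$, where $\rho_L$ is the two-dimensional representation attached to $L$. This is irreducible over $\Q$. The weights of $\TT_y$ on $y^\perp/y$ are the six distinct characters $a_i^{\pm2}$, and the Galois group permutes them transitively because $L\otimes k_y$ is a field.

By Lemma \ref{lem:integral} there is a fixed integer $n_0$, supported on $S$, such that $\Delta_0:=n_0n\Delta$ has integer coefficients on every $\Lambda_h$. Since $|\Delta(y)|\ll\|y\|^4$, we have
\begin{equation}\label{eq:floor}
\lambda_1\gg n^{-1/4},\qquad\text{and}\qquad 0<|\Delta_0(y)|\ll n\ \text{ if $y\in\Lambda_h$ and $0<\|y\|<1$}.
\end{equation}

\begin{lemma}\label{lem:first}
For $\xi<1$, we have
\[
\int_{[H]}\#\{y\in\Lambda_h:0<\|y\|\le\xi\}\,dh\ll n^\epsilon\xi^8 .
\]
\end{lemma}

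\begin{proof}
Fix an integer $m$ with $0<|m|\ll n$. The variety $\Delta_0=m$ is homogeneous under $H$, with invariant form $dy/d\Delta_0$. Let $\delta_v(m)$ be the volume of its points lying in $\Lambda\otimes\Z_v$, or in the ball of radius $\xi$ if $v=\infty$.

We unfold the contribution of this variety. Each $H(\A)$-orbit contains at most $|\ker^1(\Q,\TT_y)|$ rational orbits, where $\ker^1$ is the group of locally trivial classes. By Ono's formula \cite{Ono}, the product of this number with $\vol([\TT_y])$ is bounded. With $\rho=\rho_L\otimes\chi_{k_y}$, the contribution is therefore
\[
\ll L(1,\rho)\,\delta_\infty(m)\prod_\ell\frac{\delta_\ell(m)}{L_\ell(1,\rho)} .
\]
Here $L(1,\rho)\ll n^\epsilon$. If $\ell\notin S$ and $\ell\nmid nm$, then the factor at $\ell$ is $|H(\mathbb F_\ell)|/\ell^9\le1$.

Let $\pi_\ell(k)$ be the probability that $\Delta_0$ has valuation $k$ on $\Lambda\otimes\Z_\ell$. The function $\delta_\ell$ is the density of the values of $\Delta_0$, and it is invariant under fourth powers of units. Hence $|m|_\ell\,\delta_\ell(m)\le16\,\pi_\ell(v_\ell(m))$. In the same way, dilating the ball by factors between $1$ and $2$ gives $|m|\,\delta_\infty(m)\ll\xi^8$. By the product formula, the contribution of $m$ is $\ll n^\epsilon\xi^8\prod_{\ell\mid m}\pi_\ell(v_\ell(m))$. Finally, we have $\sum_{k\ge1}\pi_\ell(k)\le4/\ell$ whenever $\ell\notin S$ and $\ell\nmid n$, so
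\[
\sum_{0<|m|\ll n}\ \prod_{\ell\mid m}\pi_\ell(v_\ell(m))\ll\prod_{\ell\mid n}2\cdot\prod_{\ell\ll n}\Big(1+\frac4\ell\Big)\ll n^\epsilon.\qedhere
\]
\end{proof}

\subsection{Split primes}
Lemma \ref{lem:first} exactly balances the second term of Lemma \ref{lem:lagr} when all four minima are equal. We need a further saving in that range.

Let $P=T^\kappa$, where $\kappa>0$ is a small absolute constant to be chosen. Let $\cP$ be the set of primes in $(P/2,P]$ that split completely in $L$. Call a fundamental discriminant $D$ with $|D|\le T^3$ \emph{exceptional} if fewer than a quarter of the primes in $\cP$ split in $\Q(\sqrt D)$. Call $n$ \emph{exceptional} if $\gcd(n,D)>|D|^{2/5}$ for some exceptional $D$.

\begin{lemma}\label{lem:exceptional}
Only $o(T)$ integers $n\asymp T$ are exceptional. If $T$ is large, $n$ is not exceptional, and $y\in\Lambda_h$ satisfies $0<\|y\|<1$, then $\Disc(k_y)$ is not exceptional.
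\end{lemma}

\begin{proof}
We use Linnik's argument. For exceptional $D$ we have $|\sum_{p\in\cP}\chi_D(p)|\gg|\cP|$. Fix $k$ with $P^k\ge T^6$. The large sieve gives
\[
\sum_{|D|\le T^3}\Big|\sum_{p\in\cP}\chi_D(p)\Big|^{2k}\ll P^k|\cP|^k,
\]
so there are $O((\log T)^k)$ exceptional $D$. By the Siegel--Walfisz theorem over the Galois closure of $L$ \cite{Goldstein}, all of them satisfy $|D|>(\log T)^{4k}$ once $T$ is large. Each accounts for $O(T|D|^{-1/3})$ values of $n$, which proves the first claim.

By \eqref{eq:floor}, we have $k_y=\Q(\sqrt{mn})$ for an integer $m\ll n$. Put $D=\Disc(k_y)$ and $n'=\gcd(n,D)$. Then $(n/n')^2$ divides $mn$, so $|D|\ll n'^2$. As exceptional discriminants are large, the second claim follows.
\end{proof}

\begin{lemma}\label{lem:torus}
Suppose that $n$ is not exceptional, and let $y\in\Lambda_h$ satisfy $0<\|y\|<1$. Then the proportion of $t\in[\TT_y]$ with $\lambda_4(\Lambda_{th})\le P^{-3}$ is $O(1/|\cP|)$.
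\end{lemma}

\begin{proof}
Let $\cP_y$ consist of the primes $p\in\cP$ that split in $k_y$ and do not divide $n\Delta_0(y)$. By Lemma \ref{lem:exceptional}, $|\cP_y|\gg|\cP|$. For $p\in\cP_y$, the lattice $\Lambda_{th}\otimes\Z_p$ is the standard one, and $y$ is integrally equivalent to $a+bx_1x_2x_3$ with $a$ and $b$ units. The lattice is thus the direct sum of its weight spaces for $\TT_y$. Let $s_p=(p,p^{-1},1)\in\TT_y(\Q_p)$. Then $p^2\Lambda_{th}\subseteq\Lambda_{s_pth}$.

Suppose that $\lambda_4(\Lambda_{th})<1$. Any two lattice vectors of length less than $1$ pair to zero, so these vectors span a Lagrangian $U$, which contains $y$. Write the primitive generator $z$ of $\wedge^4U$ as a sum $\sum_\chi z_\chi$ of nonzero weight vectors for $\TT_y$. Say that $p\in\cP_y$ is \emph{bad for $t$} if some $z_\chi$ is not primitive in $\wedge^4\Lambda_{th}\otimes\Z_p$. If $\lambda_4\ge1$, we call no prime bad.

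Only $O(1)$ primes are bad for a given $t$. Indeed, by \eqref{eq:floor}, the coefficients of $\Delta_0$, $y$, and $z$ in a reduced basis of $\Lambda_{th}$ are integers of size $n^{O(1)}$. The Lie algebra of $\TT_y$ is the annihilator of $\Delta_0$ and $y$ in $\mathfrak{sp}_8$, so it contains an integer matrix of size $n^{O(1)}$ that separates the weights on $\wedge^4Y$. By Lagrange interpolation, the coordinates of each $z_\chi$ are algebraic numbers of bounded degree and height $n^{O(1)}$. All bad primes therefore divide one nonzero integer of size $n^{O(1)}$, and they exceed $P/2$.

Now suppose that $\lambda_4(\Lambda_{th})\le P^{-3}$. We claim that every $p\in\cP_y$ is bad for $t$ or for $s_pt$. We have $\lambda_4(\Lambda_{s_pth})<1$, and the two lattices give the same $U$. If $p$ were bad for neither, then $v_p(\chi(s_p))$ would be the same for all the weights $\chi$ occurring in $z$. The differences of these weights would span a proper Galois-stable subspace of the rational character space, which must be zero. Then $U$ would be stable under $\TT_y$, and $U/y$ would be a rational three-dimensional subrepresentation of $y^\perp/y$. This is impossible, since the six weights are conjugate.

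Multiplication by $s_p$ preserves the measure on $[\TT_y]$. So the proportion in question is at most twice the proportion of $t$ for which $p$ is bad. Averaging over $p\in\cP_y$ proves the lemma.
\end{proof}

The integral in Lemma \ref{lem:first} unfolds into integrals over the sets $[\TT_y]h$, on each of which $y$ remains a lattice vector of constant length. Inserting Lemma \ref{lem:torus}, we find for unexceptional $n$ and $\xi<1$ that
\begin{equation}\label{eq:tails}
\mu(\lambda_1\le\xi)\ll n^\epsilon\xi^8,\qquad\mu(\lambda_1\le\xi,\ \lambda_4\le P^{-3})\ll n^\epsilon\xi^8P^{-1}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:mean}}
Let $G=\Sp_8$. We use the following case of \cite[Theorem 1.5]{EMMV}. The normalizer of $\iota(H)$ is allowed to be larger than $\iota(H)$; see \cite[Lemma 2.2]{EMMV}, and \cite{ELMW} for a version with no maximality hypothesis.

\begin{theorem}[Einsiedler--Margulis--Mohammadi--Venkatesh]\label{thm:emmv}
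Let $H$ be a simply connected semisimple $\Q$-group. Let $\iota\colon H\to G$ have finite kernel, and suppose that its image is a maximal connected proper subgroup over $\overline\Q$. For $g\in G(\A)$ and $\Theta\in C_c^\infty([G])$,
\[
\int_{[H]}\Theta(\iota(h)g)\,dh-\int_{[G]}\Theta\ll\mathrm{v}^{\kappa_0}\,\mathcal S(\Theta).
\]
Here $\kappa_0>0$ and the implied constant are absolute, and $\mathcal S$ is a fixed Sobolev norm. The quantity $\mathrm{v}$ is the measure of the part of $g^{-1}\iota(H(\A))g$ lying in a fixed bounded neighborhood of the identity, for the Haar measure giving the orbit mass one.
\end{theorem}

For functions of a fixed level, $\mathcal S$ is bounded by the suprema of finitely many derivatives, weighted by a fixed power of $1/\lambda_1$.

Identify $\Lambda$ with the standard lattice $\Z^8$, which gives a map $\iota\colon H\to G$. Choose $g\in G(\R)$ carrying the standard norm to ours. The integrand in Theorem \ref{thm:mean} is $\Theta(\iota(h)g)$, where
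\[
\Theta(g')=\sum_{z\in\cC(\Q)}\Phi(gg'^{-1}z).
\]
As the datum varies, the functions $z\mapsto\Phi(gz)$ have fixed level, fixed compact support, and bounded derivatives. In particular each Lagrangian contributes boundedly many terms, so $\Theta$ and its derivatives satisfy the bound of Lemma \ref{lem:lagr}. Both $G$ and $\SL_4\ltimes\mathbb G_a^{10}$ have Tamagawa number one, so the mean value formula of Siegel and Weil \cite{Weil} gives $\int_{[G]}\Theta=\int_{\cC(\A)}\Phi$.

Over $\overline\Q$ we have $\mathfrak{sp}_8=\mathfrak{sl}_2^3\oplus\mathfrak{sl}_2^{\otimes3}$, and the second summand is irreducible. Thus $\iota(H)$ is maximal among connected subgroups. The kernel of $\iota$ is $M_L$, which has no rational points and no locally trivial cohomology classes other than zero. So $\iota(H(\A))\cap G(\Q)=\iota(H(\Q))$, and the measure in Theorem \ref{thm:emmv} is the image of Tamagawa measure. Lemma \ref{lem:integral}(3) now gives $\mathrm v\ll n^{-3+\epsilon}$.

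Multiply $\Theta$ by a smooth cutoff with values in $[0,1]$ and bounded derivatives, equal to $1$ for $\lambda_1\ge P^{-4}$ and supported where $\lambda_1\gg P^{-4}$. The product has Sobolev norm $P^{O(1)}$. If $\kappa$ is small enough, Theorem \ref{thm:emmv} shows that the region $\lambda_1\ge P^{-4}$ contributes at most $\int\Phi+o(1)$.

By \eqref{eq:floor}, the remaining region is covered by $O(\log n)$ dyadic ranges $\lambda_1\asymp\xi\le P^{-4}$. If $\lambda_4>P^{-3}$ in such a range, then $(\lambda_1\cdots\lambda_4)^{-2}\ll\xi^{-6}P^6\le\xi^{-15/2}$. Lemma \ref{lem:lagr} and \eqref{eq:tails} therefore bound the contribution of the range by
\[
n^\epsilon\big(\xi^{-15/2}\xi^8+\xi^{-8}\xi^8P^{-1}\big)\ll n^\epsilon P^{-1}.
\]
The total is $o(1)$, which completes the proof. \qed

\section{Cubic fields}\label{sec:cubic}

\subsection{Polynomials with a given leading coefficient}
The pairs $(\phi,c)$ with $\phi\in\cA(\Q_v)$ and $c\in H^1(\Q_v,A_\phi)$ form a finite covering space of $\cA(\Q_v)$. For each $v\in S$, let $\psi_v\ge0$ be a smooth compactly supported function on this space that vanishes unless $Q(c)=0$. Put
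\begin{equation}\label{eq:bar}
\overline\psi_v(\phi)=\frac1{|A_\phi(\Q_v)|}\sum_c\psi_v(\phi,c).
\end{equation}

\begin{proposition}\label{prop:count}
Suppose that, for some $v\in S$, the algebra $B_c$ is nonsplit throughout the support of $\psi_v$. Let $n\asymp T$ be squarefree, prime to $S$, and not exceptional. Then
\[
\sum_{(\phi,c)}\frac1{|A_\phi(\Q)|}\prod_{v\in S}\psi_v(\phi,c_v)\le\mathfrak S(n)\,n^3\Big(2\prod_{v\in S}\int\overline\psi_v\,d\phi+o(1)\Big).
\]
The sum is over those $\phi\in\cA(\Q)$ and $c\in H^1(\Q,A_\phi)$ that are respectively $n$-admissible and unramified at every $\ell\notin S$, and
\[
\mathfrak S(n)=\prod_{\ell\notin S}(1+C_0\ell^{-2})\prod_{\ell\mid n}(1+C_0\ell^{-1})
\]
for an absolute constant $C_0$. The estimate is uniform for $\psi_\infty$ in a bounded subset of $C_c^\infty$.
\end{proposition}

\begin{proof}
Every algebra $B=B_c$ that occurs is a division algebra. It lies in $\mathcal B_\ell$ for each $\ell\notin S$, and its corestriction is trivial because it is locally trivial. Let $\Sigma_B$ be the part of the sum belonging to $B$, and let $\psi_{v,B}$ be the restriction of $\psi_v$ to the classes with algebra $B\otimes\Q_v$.

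For $v\in S$ there is a function $\Phi_v\ge0$ on $\cC_B(\Q_v)$ such that
\[
\int_{\Hb_B(\Q_v)}\Phi_v(h^{-1}z)\,dh=\psi_v(\phi,c),\qquad\int\Phi_v\,dz=|J|_v\int\overline\psi_{v,B}\,d\phi,
\]
where $z$ is any point of the orbit attached to $(\phi,c)$. To see this, use a partition of unity to assume that $\psi_{v,B}$ is supported on one sheet above a small ball, over which we choose a section $z(\phi)$. The map $(h,\phi)\mapsto hz(\phi)$ is a covering of degree $|A_\phi(\Q_v)|$ onto its image, with Jacobian $|J|_v$. Now push forward $b(h)\psi_v/|A_\phi(\Q_v)|$, where $b$ is a bump function of integral one. For $\ell\notin S$, let $\Phi_\ell$ be the characteristic function of $\cC_B^{\mathrm{prim}}$.

Unfolding and Lemma \ref{lem:integral}(1) give
\[
\Sigma_B\prod_{\ell\notin S}\vol(\cK_{B\otimes\Q_\ell})\le\int_{[\Hb_B]}\sum_{z\in\cC_B(\Q)}\Phi(h^{-1}z)\,dh
=\int_{[\Hb_B]}\int_{[H_B]}\sum_{z\in\cC_B(\Q)}\Phi(h^{-1}h_1^{-1}z)\,dh_1\,dh .
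\]
The equality holds because the iterated integral defines an invariant measure on $[\Hb_B]$ with the same total mass.

Fix a self-dual lattice or a compatible norm for each of the finitely many local algebras at the places of $S$. Given $h$, transport all the local data by $h$. The new local lattices are self-dual up to scalars, so they become self-dual after we multiply the symplectic form by a rational number. After rescaling the norm, we have a datum of level $n$ with function $z\mapsto\Phi(h^{-1}z)$. By Theorem \ref{thm:mean}, the inner integral is at most $\int\Phi+o(1)$.

The Tamagawa number of $\Hb_B$ is $2$, and $\prod_{v\in S}|J|_v=1$. As $B$ is determined by its localizations, we may bound the sum over $B$ by the sum over all collections of local algebras. Lemma \ref{lem:integral}(2) then gives the result.
\end{proof}

\subsection{Assembling the ingredients}
We prove a refinement of Theorem \ref{thm:selmer} that will be needed for quartic fields.

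\begin{theorem}\label{thm:refined}
Let $\cF$ be a family, and let $p\nmid2N_E$ split completely in $L$ and in every $K\in\cF$. For a subgroup $W\subseteq H^1_\ur(\Q_p,E[2])$, put
\[
s_W(K)=\#\{c\in\Sel(K):c_p\in M_K\otimes W\}.
\]
Then for every $C>0$, the average of $\min(s_W(K),C)$ over $\cF$ has limit superior at most $1+|W|^2/8$.
\end{theorem}

\begin{proof}
\emph{Step 1: duality.} Let $\Sel^p(K)$ be the Selmer group with no condition at $p$. By Poitou--Tate duality, its image in $H^1(\Q_p,A_K)\simeq\mathbb F_2^8$ has order $16$. By Lemma \ref{lem:Q} and reciprocity, $Q$ vanishes on this image. The form $Q$ is nondegenerate and vanishes on $\cL_p$, so it has $135$ nontrivial zeros. If $\gamma$ is one of these, put
\[
\beta(\gamma)=\tfrac1{15}+\mathbf 1_{\gamma\in M_K\otimes W},
\]
and put $\beta(\gamma)=0$ for all other $\gamma$, including $\gamma=0$. In $\Sel^p(K)$ there are exactly fifteen times as many classes with $c_p\ne0$ as with $c_p=0$. Therefore
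\begin{equation}\label{eq:beta}
s_W(K)=\sum_{c\in\Sel^p(K)}\beta(c_p),\qquad\sum_\gamma\beta(\gamma)=8+|W|^2 .
\end{equation}

\emph{Step 2: from fields to polynomials.} Let $S$ contain $S_0$, $p$, and the places defining $\cF$. Write $o_S(1)$ for a quantity that tends to zero as $S$ exhausts the primes, uniformly in the choices below. By subdividing $\cF$, we may assume that $K\otimes\Q_v$ is prescribed for every $v\in S$. We discard the fields whose discriminant has a square factor prime to $S$, which form a proportion $o_S(1)$ \cite{DH,BST}. We also discard $L$.

Each remaining field corresponds to two $\SL_2(\Z)$-classes of integral binary cubic forms $F$ of the same discriminant. It is enough to treat averages weighted by $\varphi(|\Disc(F)|/X)$ with $0\le\varphi\in C_c^\infty(\R_{>0})$, and $\sum_F$ will denote this weighted sum. Put $T=X^{1/4}$.

A primitive vector $u\in\Z^2$ may be moved to $(1,0)$. This turns $F$ into a polynomial
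\[
f=mx^3+f_1x^2+f_2x+f_3,\qquad m=F(u),
\]
which is well defined up to integer translation. We weight the triples $(F,u,\gamma)$ with $\beta(\gamma)\neq0$ by a product of local factors $\Omega_v$, $v\in S$.

At infinity, fix a real form $F_0$ of discriminant $\pm1$, with the sign of the family, and a bump function $\Omega_0$ supported where $F_0>0$. For a large parameter $R$, let $\Omega_\infty$ be the sum of $R^{-2}\Omega_0(gu/R)$ over the one or three elements $g\in\SL_2(\R)$ with $F=|\Disc(F)|^{1/4}F_0\circ g$.

At a prime $\ell\in S$ we impose the condition $v_\ell(m)\le e$, for a large fixed $e$. At $p$ we also require that the algebra $B_\gamma$ formed from $f/m$ be nonsplit. These conditions define a nonempty compact open set of primitive $u\in\Z_\ell^2$. At $p$ this follows from Lemma \ref{lem:nonsplit}, because the ratio $t$ there is the cross ratio of $u$ with the roots of $F$. Let $\Omega_\ell$ be the characteristic function of this set divided by its density among primitive vectors.

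Let $\Omega^*(F,\gamma)$ be the sum of $\prod_v\Omega_v$ over all primitive $u$. With $\Omega_0$ suitably normalized, it tends to $1$ as $R\to\infty$, uniformly when the lattice $g\Z^2$ lies in a compact set. It is also bounded independently of $F$ and $R\ge1$, since a unimodular plane lattice has $O(R^2)$ primitive vectors of length $O(R)$. The shapes of cubic fields are equidistributed \cite{BH}, so we may fix $R$ for which the average of $\max_\gamma|\Omega^*(F,\gamma)-1|$ is as small as we like.

Write $n$ for the part of $m$ prime to $S$. Call $u$ \emph{good} if $n$ is not exceptional and $\ell^2\nmid n\Disc(F)$ for all $\ell\notin S$. Let $\Omega(F,\gamma)$ be the sum of $\prod_v\Omega_v$ over good $u$.

\emph{Step 3: counting.} Define local weights $\Psi_v(f,c)$ to be $\Omega_v\cdot\mathbf 1_{c\in\cL_v}$ for $v\ne p$, and $\Omega_p\cdot\beta(c)$ for $v=p$. We include the factor $\varphi$ in $\Psi_\infty$, and we include in $\Psi_\ell$ the condition that $f\in\Z_\ell[x]$ define the maximal order of the prescribed algebra. Define $\overline\Psi_v$ as in \eqref{eq:bar}, and let
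\[
\mathcal V=\int_{0\le f_1<3m}\overline\Psi_\infty\,df\cdot\prod_{\ell\in S}\int_{\Z_\ell^4}\overline\Psi_\ell\,df\asymp X .
\]
By Lemma \ref{lem:basic}(2), we have $\prod_v\overline\Psi_v=\frac1{16}\sum_\gamma\beta(\gamma)\prod_v\Omega_v$.

The real region here is the dilate by $T$ of a fixed bounded set, so the sum of $\prod_v\overline\Psi_v$ over its integer points is $(1+o(1))\mathcal V$. The polynomials that are reducible or cyclic, or for which $n$ is exceptional, contribute $o(X)$. The condition $\ell^2\mid m\Disc(f)$ has density $O(\ell^{-2})$. We may sieve it out, using the uniformity estimate of \cite{DH} for $\ell^2\mid\Disc(f)$ and Ekedahl's sieve \cite{Ekedahl} for $\ell\mid\gcd(m,\Disc(f))$. Hence, as $X\to\infty$,
\begin{equation}\label{eq:sieve}
(1-o_S(1)-o(1))\,\mathcal V\le\frac1{16}\sum_F\sum_\gamma\beta(\gamma)\Omega(F,\gamma)\le\frac1{16}\sum_F\sum_\gamma\beta(\gamma)\Omega^*(F,\gamma)\le(1+o(1))\,\mathcal V .
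\end{equation}

We claim that
\begin{equation}\label{eq:key}
\sum_F\ \sum_{c\in\Sel^p(K)}\beta(c_p)\,\Omega(F,c_p)\le(2+o_S(1)+o(1))\,\mathcal V .
\end{equation}
Fix $m$. The polynomials with this leading coefficient, up to integer translation, are of the form $m\phi(x+t)$ with $\phi\in\cA(\Q)$ and $t\in\Q/\Z=\bigoplus_\ell\Q_\ell/\Z_\ell$. For good $u$, the polynomial $\phi$ is $n$-admissible outside $S$, and it determines the components of $t$ there. We may therefore apply Proposition \ref{prop:count} with
\[
\psi_\infty(\phi,c)=\Psi_\infty(m\phi,c),\qquad\psi_\ell(\phi,c)=\sum_{t\in\Q_\ell/\Z_\ell}\Psi_\ell(m\phi(x+t),c).
\]
Its hypotheses hold by Lemma \ref{lem:Q} and the choice of $\Omega_p$, and $A_\phi(\Q)=0$ for our fields. As $m$ varies, each $\psi_\ell$ ranges over a finite set and $\psi_\infty$ over a bounded set.

The map $(t,\phi)\mapsto(f_1,f_2,f_3)$ has Jacobian $3m^3$, and $\prod_{v\in S}|3m^3|_v=n^3$. So the contribution of $m$ is at most
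\[
\mathfrak S(n)\Big(2\prod_{v\in S}\int\overline\Psi_v\,df_1\,df_2\,df_3+o(T^3)\Big).
\]
The mean of $\mathfrak S(n)$ is $1+o_S(1)$ as $m$ runs over any residue class to a modulus supported on $S$. Summing over $m$ proves \eqref{eq:key}.

\emph{Step 4: conclusion.} Let $\epsilon>0$, and take first $S$, then $R$, and then $X$ large. By \eqref{eq:sieve} and the choice of $R$, we have $\Omega(F,\gamma)\ge1-\epsilon$ for all $135$ values of $\gamma$, except for a proportion at most $\epsilon$ of the forms $F$. For the same reasons, $\mathcal V\le(1+\epsilon)\frac{8+|W|^2}{16}\sum_F1$. Combining \eqref{eq:beta} and \eqref{eq:key}, the average of $\min(s_W,C)$ is at most
\[
C\epsilon+\frac{(2+\epsilon)(1+\epsilon)}{1-\epsilon}\cdot\frac{8+|W|^2}{16}.
\]
Letting $\epsilon\to0$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:selmer} and \ref{thm:cubic}]
Sort the fields $K\in\cF$ by the least prime $p\nmid2N_E$ that splits completely in both $K$ and $L$. Up to a set of arbitrarily small density, this writes $\cF$ as a finite disjoint union of families to which Theorem \ref{thm:refined} applies. Taking $|W|=4$, we find for every $C$ that the average of $\min(|\Sel(K)|,C)$ has limit superior at most $3$. Theorem \ref{thm:selmer} follows on keeping the fields with $|\Sel(K)|\le C$, where $C$ tends to infinity sufficiently slowly with $|\Disc(K)|$.

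We now apply Lemma \ref{lem:basic}. Part (1) of Theorem \ref{thm:cubic} follows from the case $C=2^r$. In part (2), $|\Sel(K)|$ is either $1$ or at least $4$, so it is $1$ for at least $1/3$ of the fields. In part (3), it is either $2$ or at least $8$, so it is $2$ for at least $5/6$ of the fields.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d=3$]
By the preceding proof, we need only exhibit totally real families with each root number. If every bad prime splits completely, then $w(E/K)=w(E/\Q)^3$, so $w(E,\rho_K)=+1$. Now let $\ell$ divide the denominator of $j(E)$. Choose a quadratic extension $k/\Q_\ell$ over which $E$ has split multiplicative reduction, so that $w(E/k)=-1$. Replacing $\Q_\ell^3$ by $\Q_\ell\times k$ changes the sign.
\end{proof}

\section{Quartic fields}\label{sec:quartic}

Let $K$ be a noncyclic cubic field. The group $H^1(\Q,M_K)$ consists of the classes $\alpha\in K^\times/K^{\times2}$ of square norm. Each nontrivial $\alpha$ defines an $S_4$-quartic field $K_\alpha$ with cubic resolvent $K$, and the standard representation of $K_\alpha$ is induced from the character of $K(\sqrt\alpha)/K$. Writing $E^\alpha$ for the quadratic twist, we thus have
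\begin{equation}\label{eq:quartic}
\begin{gathered}
\Disc(K_\alpha)=\Disc(K)\cdot N\mathfrak d_{K(\sqrt\alpha)/K},\\
\rk_2(E/K_\alpha)-\rk_2(E/\Q)=\rk_2(E^\alpha/K).
\end{gathered}
\end{equation}
This is also the starting point of \cite{Keliher}. Our task is to find, for a positive proportion of $K$, an $\alpha$ of bounded conductor with $\dim\Sel_2(E^\alpha/K)=r$.

\subsection{Twisting at a split prime}
We follow the method of Mazur and Rubin \cite{MR}; see also \cite{KMR}. A collection of local square classes $\alpha_w$ at the places of $K$, almost all of them units, defines a \emph{twisted Selmer group} in $H^1(K,E[2])$ by means of the Kummer images of the curves $E^{\alpha_w}$. At a good odd prime $w$, the local condition is the same as that of $E$ if $\alpha_w$ is a unit or if $E(K_w)[2]=0$.

\begin{lemma}\label{lem:twist}
Let $w$ be a good odd prime with $E[2]\subseteq E(K_w)$, and consider a twisted Selmer group for which $\alpha_w$ is a unit. If it maps onto $H^1_\ur(K_w,E[2])$, then changing $\alpha_w$ to either ramified class replaces the group by the kernel of this map. Otherwise, at least one of the two ramified classes leaves its dimension unchanged.
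\end{lemma}

\begin{proof}
Let $\partial$ be the local Kummer map of $E$, whose image is unramified. For a ramified quadratic character $\chi$, the Kummer image of the twist is $\{\partial(x)+\chi\otimes x:x\in E[2]\}$. The three possible local conditions are therefore pairwise transverse. They are isotropic for the quadratic form $q_E$ of \eqref{eq:qE}, which is the same for all twists. Hence they make up one of the two rulings of a split quadric surface over $\mathbb F_2$.

Drop the condition at $w$. By duality and reciprocity, the image at $w$ of the resulting group is an isotropic plane $\Pi$. The dimension of the Selmer group is a constant plus the dimension of the intersection of $\Pi$ with the local condition. If $\Pi$ lies in the other ruling, it meets all three conditions in a line. If not, it is equal to one of them and meets the others trivially. Both assertions follow.
\end{proof}

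\subsection{Proof of Theorem \ref{thm:main} for $d=4$}
Since $H^1(\mathrm{Gal}(\Q(E[2])/\Q),E[2])=0$ and $E[2]$ is irreducible, a nonzero class in $H^1(\Q,E[2])$ restricts to a surjective homomorphism on the absolute Galois group of $\Q(E[2])$. It therefore vanishes at one quarter of the primes that split completely in $L$. In particular, the three nonzero classes of any two-dimensional subspace are simultaneously nonzero at infinitely many such primes.

Write $\dim\Sel_2(E/\Q)=2k+s$ with $s\in\{0,1\}$. By induction we may choose good odd primes $q_1,\dots,q_k$, split completely in $L$, for which
\begin{equation}\label{eq:onto}
\Sel_2(E/\Q)\to\bigoplus_{i\le k}H^1_\ur(\Q_{q_i},E[2])
\end{equation}
is onto. If $(r,s)=(0,1)$, choose one more such prime $p=q_{k+1}$ at which the generator $c_0$ of the kernel is nonzero. Let $W$ be the span of its localization.

Let $\Sigma$ consist of the $q_i$, the places dividing $2N_E\infty$, and one good odd prime $q_0$ that is inert in $L$. Let $\Sigma'$ be a set of $t$ further primes inert in $L$, with $t$ to be chosen. Let $\cF$ be a totally real family of root number $(-1)^{r-s}$, defined by conditions at $\Sigma\cup\Sigma'$, in which $q_0$, the other $q_i$, and the primes of $\Sigma'$ split completely. By \cite{DH,BST}, for large $X$ it contains $\gg_\Sigma12^{-t}X$ fields of discriminant at most $X$.

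\emph{Choosing the local classes.} We claim that for at least $1/3$ of $K\in\cF$ there are primes $\mathfrak q_i\mid q_i$, $i\ge1$, such that
\begin{equation}\label{eq:onto2}
\Sel_2(E/K)\to\bigoplus_{i\ge1}H^1_\ur(K_{\mathfrak q_i},E[2])
\end{equation}
is onto, with kernel of dimension $r$. If $r\ge s$, then by \eqref{eq:onto} this holds whenever $\dim\Sel(K)=r-s$, and the claim follows from the proof of Theorem \ref{thm:cubic}.

Suppose instead that $(r,s)=(0,1)$. At least $5/6$ of the fields have $\dim\Sel(K)=1$, and by Theorem \ref{thm:refined} at most $1/2$ have $s_W(K)\ge2$. So for at least $1/3$, the group $\Sel(K)$ is generated by a class $c$ with $c_p\notin M_K\otimes W$. Choose $\mathfrak q_1,\dots,\mathfrak q_k$ arbitrarily. The classes that vanish at these primes are spanned by $c_0$ and $c+c_1$ for some $c_1\in\Sel_2(E/\Q)$. Modulo $W$, the three components of $c_p$ sum to zero and are not all zero, so they take both possible values. Hence $c+c_1$ lies outside $W$ at some prime $\mathfrak q_{k+1}\mid p$. This proves the claim.

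For such a field $K$, start with all $\alpha_w$ trivial, and then make $\alpha_w$ ramified at each $\mathfrak q_i$. By Lemma \ref{lem:twist}, the twisted Selmer group becomes the kernel of \eqref{eq:onto2}. Since $r\le1$, the same lemma allows us to make $\alpha_w$ ramified at a second prime above each $q_i$, one prime at a time, while keeping the dimension equal to $r$. At the third prime above $q_i$, take the product of the other two classes, which is a unit. Above $q_0$, take any nontrivial class of square norm. These last choices do not affect the local conditions. We have now constructed a nonzero element of $\bigoplus_{v\in\Sigma}H^1(\Q_v,M_K)$ whose twisted Selmer group has dimension $r$.

\emph{Finding a global class.} By Poitou--Tate duality, this element comes from some $\alpha\in H^1(\Q,M_K)$ unramified outside $\Sigma\cup\Sigma'$, unless there is a nonzero class $\alpha'\in H^1(\Q,M_K)$ that is unramified outside $\Sigma$ and trivial at $\Sigma'$. In that event $K_{\alpha'}$ is an $S_4$-field of discriminant $O_\Sigma(X)$ in which every prime of $\Sigma'$ splits completely. By Bhargava's count of quartic fields with local conditions \cite{Bhargava}, for large $X$ there are $O_\Sigma(24^{-t}X)$ such fields. We fix $t$ large enough that $\gg X$ cubic fields remain.

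For each of these, ramification at $\Sigma'$ does not alter the local conditions, because $E$ has no $2$-torsion there. Hence $\dim\Sel_2(E^\alpha/K)=r$. As $E(K)[2]=0$ and $r\le1$, the Cassels--Tate pairing gives $\rk_2(E^\alpha/K)=r$. The fields $K_\alpha$ are totally real, and they are distinct because their resolvents are. By \eqref{eq:quartic} they have discriminant $O(X)$ and the required Selmer rank. \qed

\subsection{Limitations}
Our results fall short of the full conjecture of \cite{LOT} in several ways. A single moment cannot show that the growth is at most one for almost all fields, and we have no parametrization for $d\ge5$. Parts (2) and (3) of Theorem \ref{thm:cubic} would hold for complex cubic fields too, with the same proof, given the $2$-parity conjecture over those fields. When $r=1$, we control the Selmer rank and do not produce a point. Finally, the hypothesis $E(\Q)[2]=0$ is used throughout, most seriously in Lemma \ref{lem:torus}, which depends on the irreducibility of $\rho_L$.

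\end{document}
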